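\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\F{\mathbb F}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cL{\mathcal L}
\newcommand\cR{\mathcal R}
\newcommand\Sel{\operatorname{Sel}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Frob{\operatorname{Frob}}
\newcommand\Mat{\operatorname{Mat}}
\newcommand\inv{\operatorname{inv}}
\newcommand\avg{\operatorname*{avg}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{The proportion of locally soluble genus one curves
$dz^2=f(x,y)$ that have a Brauer--Manin obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
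Order the equations $dz^2=f(x,y)$, with $d$ an integer and $f$ an integral
binary quartic form, by the size of their coefficients. We prove that exactly
75\% of those with points everywhere locally have a Brauer--Manin
obstruction, and so fail the Hasse principle. The same holds for the twists of
any fixed quartic with Galois group $S_4$ and a real root. For almost all of
the other 25\% the Jacobian has $2^\infty$-Selmer corank one. Granting the
recently announced $2$-converse theorem, the proportion with a rational point
is therefore exactly $1/4$.
\end{abstract}

\section{Introduction}

This paper determines how often the Brauer--Manin obstruction makes the Hasse
principle fail for the genus one curves
\begin{equation}\label{eq:curve}
C_d:\quad dz^2=f(x,y).
\end{equation}
Here $d$ is a nonzero integer and $f\in\Z[x,y]$ is a binary quartic form of
nonzero discriminant. Let $H(f)$ be the largest absolute value of a
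coefficient of $f$, and let $E_d$ be the Jacobian of $C_d$. We call $C_d$
\emph{locally soluble} if it has a point over every completion of $\Q$, and
\emph{unobstructed} if its Brauer--Manin set is nonempty. By the
\emph{corank} of $E_d$ we mean that of $\Sel_{2^\infty}(E_d)$.

For $d=1$, Bhargava, Cremona and Fisher \cite{BCF} found that about 75.96\% of
these curves are locally soluble. Bhargava \cite{Bh} proved that a positive
proportion of the locally soluble ones have a rational point and that a
positive proportion do not, and he conjectured that the proportions are $1/4$
and $3/4$. We obtain these constants when $d$ varies along with the other
five coefficients.

\begin{theorem}\label{thm:all}
Among the locally soluble equations \eqref{eq:curve} with $|d|\le X$ and
$H(f)\le X$, the proportion that are unobstructed tends to $1/4$ as
$X\to\infty$, and the proportion with corank at least $2$ tends to $0$. The
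same holds with $|d|\le X$ replaced by $|d|\le D$, where
$\exp((\log X)^\eta)\le D\le X$ for some fixed $\eta>0$.
\end{theorem}

It is not necessary to average over $f$. Call $f$ \emph{generic} if its Galois
group is $S_4$.

\begin{theorem}\label{thm:fixed}
Let $f$ be generic. Let $N(D)$ be the number of $d$ with $|d|\le D$ for which
$C_d$ is locally soluble, and let $N^-(D)$ be the number of these for which
$E_d$ has root number $-1$. As $D\to\infty$, only $o(N(D))$ of the locally
soluble $C_d$ have corank at least $2$, and
\[
\#\{d : |d|\le D,\ C_d\text{ is unobstructed}\}=\tfrac12N^-(D)+o(N(D)).
\]
If $f$ has a real root, this number is $(\frac14+o(1))N(D)$. The same
statements hold when $d$ is restricted to be squarefree.
\end{theorem}

Both theorems are unconditional. To produce rational points one needs the
$2$-converse statement
\begin{equation}\tag{C}
\text{every elliptic curve over $\Q$ of corank one has rank one.}
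\end{equation}
This would follow from the finiteness of Tate--Shafarevich groups, and a proof
has been announced in the preprint \cite{OA}. It is used only in the following
corollary.

\begin{corollary}\label{cor:points}
In the families of Theorem~\ref{thm:all}, and among the twists of any generic
quartic with a real root, at least $3/4$ of the locally soluble curves have no
rational point. Given {\rm(C)}, exactly $1/4$ of them have a rational point.
\end{corollary}

For example, the corollary applies to $dz^2=x^4-xy^3-y^4$. Our method needs
$d$ to have many prime factors, and Bhargava's conjecture for $d=1$ remains
open.

The closest earlier result is due to Bartel and Morgan \cite{BM}. They treat
quartics with Galois group contained in $V_4$, under a hypothesis on the
$4$-torsion, and find the distribution of the $2$-Selmer groups of locally
soluble twists. Given (C), they deduce that more than 41\% of the curves in
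suitable subfamilies of odd corank have a rational point. They suggest that an
adaptation of Smith's work should reach other Galois groups and higher
descents. Smith's theorems \cite{Sm1,Sm2} on $2^\infty$-Selmer groups do not
apply as they stand, for two reasons. The locally soluble twists have density
zero, since $N(D)$ has order $D/(\log D)^{3/8}$ (compare \cite{No}). Moreover
their Selmer groups all contain the class of $f$, and this is the very class
whose divisibility is in question. Both features also occur for the negative
Pell equation, where the density was found by Koymans and Pagano \cite{KP}.

The proof has two steps. First we vary the prime factors of $d$ whose
Frobenius is a transposition. This gives the distribution of $\Sel_2(E_d)$,
through the Markov chain of Swinnerton-Dyer \cite{SD} and Klagsbrun, Mazur and
Rubin \cite{KMR2}. Then we vary prime factors whose Frobenius is a $3$-cycle.
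This leaves $\Sel_2(E_d)$ unchanged, and we show that it makes all the higher
Cassels--Tate pairings equidistributed. The idea of taking alternating sums
over cubes of twists is Smith's \cite{Sm1}. We compute these sums with a
matrix over a group ring, in the spirit of \cite{MR05}; for one-dimensional
cubes the result is essentially the variation formula of Smith \cite{Sm0} and
Morgan \cite{Mo}. The class of $f$ needs no special treatment here. The cost
is that the governing fields depend on all of $d$, and we control them with the
averaged Chebotarev theorem of Lemke Oliver and Smith \cite{LOS}.

Section~\ref{sec:twists} proves a version of Theorem~\ref{thm:fixed} in which
$f$ may vary with $D$. The analytic preparation is in \S\ref{ss:notation} and
\S\ref{ss:counts}, the main argument is in \S\ref{ss:proof}, and root numbers
are treated in \S\ref{ss:root}. Theorem~\ref{thm:all} and
Corollary~\ref{cor:points} are deduced in Section~\ref{sec:all}.

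\section{The density of unobstructed twists of a binary quartic}
\label{sec:twists}

\subsection{Notation and preliminaries}\label{ss:notation}

Let $f$ be generic, with invariants $I,J$, discriminant $\Delta$ and splitting
field $L$. The curve $E_d$ is $y^2=x^3-27d^2Ix-27d^3J$, of discriminant
$2^43^{12}d^6\Delta$. The Galois module $A=E_d[2]$ does not depend on $d$, and
$\Gal(\Q(A)/\Q)=S_3$. We write $e:A\times A\to\F_2$ for the Weil pairing. The
roots of $f$ form a torsor under $A$. Its class $\alpha\in H^1(\Q,A)$ is
nonzero, and $C_d$ is the $2$-covering of $E_d$ with class $\alpha$. So $C_d$
is locally soluble if and only if $\alpha\in\Sel_2(E_d)$.

Since $A$ has no nonzero rational point, $\Sel_2(E_d)=\Sel_{2^\infty}(E_d)[2]$.
Put
\[
V_j=2^{j-1}\bigl(\Sel_{2^\infty}(E_d)[2^j]\bigr),\qquad
V_\infty=\bigcap_{j\ge1}V_j .
\]
Then $V_1=\Sel_2(E_d)$, and $\dim V_\infty$ is the corank. The Cassels--Tate
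pairing $\mathrm{CT}$ on $\Sel_{2^\infty}(E_d)$ is alternating, and its kernel
is the maximal divisible subgroup \cite{Ca}. Hence
\[
(a,b)_j=\mathrm{CT}(a',b),\qquad\text{where }2^{j-1}a'=a,
\]
is an alternating form on $V_j$ with kernel $V_{j+1}$. By Manin's description
of the obstruction for torsors under abelian varieties (see
\cite[\S6.2]{Sk}), a locally soluble $C_d$ is unobstructed exactly when its
class in the Tate--Shafarevich group is divisible. That is,
\begin{equation}\label{eq:manin}
C_d\text{ is unobstructed}\iff\alpha\in V_\infty .
\end{equation}

A prime $p\nmid6\Delta$ has \emph{type} $1$, $2$ or $3$ according to the order
of $\Frob_p$ on $A$. For type~$2$ the space $H^1(\Q_p,A)$ is a plane, and for
type~$3$ all $H^i(\Q_p,A)$ vanish. Let $\cR$ be the set of $p\nmid6\Delta$ such
that $f$ has a root in $\mathbb P^1(\F_p)$. The primes in $\cR$ of types
$1,2,3$ correspond to the identity, the transpositions and the $3$-cycles of
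$S_4$. Their densities are $1/24$, $1/4$ and $1/3$. Let $\Sigma_0$ consist of
$\infty$, $2$, $3$ and the primes whose square divides $\Delta$. The
\emph{Kummer image} of $E_d$ at $v$ is the image of $E_d(\Q_v)$ in
$H^1(\Q_v,A)$.

\begin{lemma}\label{lem:local}
If $p\notin\Sigma_0$ and $v_p(d)$ is even, then $C_d(\Q_p)\ne\emptyset$ and the
Kummer image at $p$ is the unramified subgroup. If $p\nmid6\Delta$ and $v_p(d)$
is odd, then the Kummer image meets the unramified subgroup trivially, and
$C_d(\Q_p)\ne\emptyset$ if and only if $p\in\cR$.
\end{lemma}

\begin{proof}
In the first case we may assume $p\nmid d$. As $p^2\nmid\Delta$, the reduction
of $f$ is not a constant times a square. So $C_d$ has absolutely irreducible
reduction, and has a $\Q_p$-point by \cite[Proposition~10]{BCF}. The statement
on the Kummer image holds because $E_d$ has reduction type $I_0$ or $I_1$.

In the second case the statement on the Kummer image is
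\cite[Lemma~2.11]{MR10}. A root of $f$ modulo $p$ lifts to a point with $z=0$.
If there is no root, then all nonzero values of $f$ have even valuation.
\end{proof}

\begin{lemma}\label{lem:indep}
Let $a_1,\dots,a_r\in H^1(\Q,A)$ be linearly independent, and let $F/\Q$ be
abelian. Then $(a_1,\dots,a_r)$ restricts to a surjective homomorphism
$G_{F(A)}\to A^r$.
\end{lemma}

\begin{proof}
The module $A$ is absolutely simple and $H^1(S_3,A)=0$, which gives the case
$F=\Q$. In general the image is therefore a submodule of $A^r$ such that
$G_\Q$ acts trivially on the quotient. That quotient must be zero.
\end{proof}

We need the Chebotarev theorem in fields of large discriminant. The following
is \cite[\S1.2]{LOS} with $\epsilon=1/(200n)$. For each $n\ge2$ there is a set
of \emph{$n$-bad} Galois fields of degree at most $n$, of which
$O_n(Y^{1/(100n)})$ have absolute discriminant $\Delta_K\le Y$, with this
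property: if $K\ne\Q$ is Galois of degree at most $n$ and is not $n$-bad, then
every faithful irreducible character $\chi$ of $\Gal(K/\Q)$ satisfies
\begin{equation}\label{eq:LOS}
\Bigl|\sum_{p\le x}\chi(\Frob_p)\Bigr|\le
\frac{x}{\log x}\exp\bigl(-c_n\sqrt{\log x}\bigr)
\qquad\text{for }x\ge(\log\Delta_K)^{2+100n^2}.
\end{equation}
Here $c_n>0$, and ramified primes are omitted. Let $m_K$ be the product of the
primes ramified in $K$. Since $\Delta_K\ll_n m_K^n$, we have
\begin{equation}\label{eq:bad}
\#\{K\text{ $n$-bad}: m_K\le Y\}\ll_n Y^{1/100}.
\end{equation}

Given $D$, call a nonzero integer $N$ \emph{$n$-exceptional} if
$\gcd(N,m_K)\ge m_K^{1/4}$ for some $n$-bad field $K$ with
$m_K>(\log D)^{10}$. Multiples of $n$-exceptional integers are $n$-exceptional.
Summing over $K$ and over the divisors of $m_K$, we get from \eqref{eq:bad} that
\begin{equation}\label{eq:exc}
\#\{d : |d|\le D,\ d\text{ is $n$-exceptional}\}\ll_n D/(\log D)^2.
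\end{equation}

Put $\ell=\log\log D$. A sequence of pairs $(f,D)$, with $f$ generic and
$D\to\infty$, is \emph{admissible} if there is a constant $M\ge1$ such that,
for $D$ large:
\begin{itemize}
\item[(A1)] $\log H(f)\le(\log D)^M$, and $\Delta$ has at most $M\ell$ distinct
prime factors;
\item[(A2)] no square greater than $M$ divides $\Delta$, and
$\dim\Sel_2(E_1)\le M$;
\item[(A3)] for each $n$, the integer $\Delta$ is not $n$-exceptional once $D$
is large in terms of $n$.
\end{itemize}
Any sequence with $f$ fixed is admissible. For the rest of this section we fix
an admissible sequence, and limits are taken along it.

Let $\cL$ be the set of $d$ with $|d|\le D$ and $C_d$ locally soluble. Every
argument below applies equally if $\cL$ is restricted to squarefree $d$. Let
$\cL^\pm\subseteq\cL$ be the subset where $E_d$ has root number $\pm1$. By
Monsky's theorem \cite{Mon}, $d\in\cL$ lies in $\cL^-$ exactly when
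$\dim\Sel_2(E_d)$ is odd.

\begin{theorem}\label{thm:uniform}
Along an admissible sequence, the corank of $E_d$ is at least $2$ for only
$o(\#\cL)$ of the $d\in\cL$, and $C_d$ is unobstructed for
$\frac12\#\cL^-+o(\#\cL)$ of them.
\end{theorem}

\begin{lemma}\label{lem:cheb}
Fix $n$ and $\eta,B>0$. Let $d,d'$ be nonzero integers in $[-D,D]$ that are not
$n$-exceptional. Let $F/\Q$ be Galois of degree at most $n$ and unramified at
all primes not dividing $6\Delta dd'$. If $\phi$ is a class function on
$\Gal(F/\Q)$ with $|\phi|\le1$ and mean $\bar\phi$, then
\[
\sum_{p\le x}\phi(\Frob_p)=\bar\phi\operatorname{Li}(x)+O\bigl(x(\log D)^{-B}\bigr)
\qquad\text{for }x\ge\exp((\log D)^\eta).
\]
\end{lemma}

\begin{proof}
By the prime number theorem we may take $\phi$ to be a faithful irreducible
character of a subfield $K\ne\Q$. By (A1), $\log\Delta_K\ll(\log D)^M$, so
\eqref{eq:LOS} applies unless $K$ is $n$-bad. Suppose that it is. Since
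$m_K\mid6\Delta dd'$ and none of $\Delta,d,d'$ is $n$-exceptional, we have
$m_K\le(\log D)^{10}$ for $D$ large. So $\Delta_K\le(\log x)^{O(1)}$. The
estimate is then the Siegel--Walfisz form of the Chebotarev theorem, which
follows from \cite{LO}, Stark's reduction of exceptional zeros to quadratic
subfields \cite{St}, and Siegel's theorem.
\end{proof}

\subsection{Counts of locally soluble twists}\label{ss:counts}

\begin{lemma}\label{lem:lower}
We have
\[
\#\cL\gg_M\frac{D}{\log D}\exp\Bigl(\sum_{p\in\cR,\ p\le D}\frac1p\Bigr)
=D(\log D)^{-3/8+o(1)}.
\]
\end{lemma}

\begin{proof}
The equality follows from Lemma~\ref{lem:cheb} with $\eta$ arbitrarily small.
Let $c=f(1,0)$. Let $m_0$ be the squarefree integer supported on $\Sigma_0$
such that $cm_0$ is positive and has even valuation at the primes of
$\Sigma_0$. Consider $d=m_0mp$, where $m\le D^{1/3}$ is a product of distinct
primes of $\cR$, and $p\in\cR$ exceeds $D^{1/2}$. By Lemma~\ref{lem:local},
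$C_d$ is locally soluble provided that $cd$ is a square in $\Q_v$ for all
$v\in\Sigma_0$.

This condition prescribes $\Frob_p$ in a multiquadratic field of degree
$O_M(1)$. It is compatible with $p\in\cR$, because $S_4$ has elements of both
signs with a fixed point. By Lemma~\ref{lem:cheb}, each $m$ contributes
$\gg_M D/(m\log D)$ elements of $\cL$. Finally, the product of $\sum_m1/m$ with
$\prod_{p\le D,\,p\notin\cR}(1+1/p)$ is $\gg\log D$.
\end{proof}

Put $D_0=\exp((\log D)^{1/1000})$. Divide $(D_0,\infty)$ into consecutive
\emph{short intervals} of the form $(x,x+x(\log D)^{-3}]$. Say that $d$ is
\emph{spaced} if its prime factors above $D_0$ divide it exactly once, do not
divide $\Delta$, and lie in different short intervals. Let $n_i$ be the number
of these factors of type $i$, and let $n_0$ be the number of primes $p\le D_0$
dividing $d$. Say that $d$ is \emph{typical} if it is spaced and
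\begin{equation}\label{eq:typical}
n_0+n_1+n_2+n_3\le10\ell,\qquad n_3\ge\ell/100,\qquad
n_2-2n_1-2n_0\ge\ell/50 .
\end{equation}

\begin{lemma}\label{lem:typical}
All but $o(\#\cL)$ elements of $\cL$ are typical.
\end{lemma}

\begin{proof}
A direct count shows that $O(D/(\log D)^2)$ integers in $[-D,D]$ are not
spaced. If $d\in\cL$ is spaced, its prime factors above $D_0$ lie in $\cR$.
For a multiplicative function $g\ge0$ that is bounded on prime powers,
$\sum_{d\le D}g(d)\ll\frac{D}{\log D}\exp(\sum_{p\le D}g(p)/p)$ by \cite{HR}.
With Lemma~\ref{lem:cheb} this gives, for fixed $z_i>0$,
\[
\sum_{d\in\cL\text{ spaced}}z_0^{n_0}z_1^{n_1}z_2^{n_2}z_3^{n_3}
\le D(\log D)^{-1+z_0/1000+z_1/24+z_2/4+z_3/3+o(1)}.
\]
For the three conditions in \eqref{eq:typical}, take $(z_0,z_1,z_2,z_3)$ to be
$(2,2,2,2)$, $(1,1,1,\frac12)$ and $(\frac94,\frac94,\frac23,1)$ respectively.
Each condition then fails for $O(D(\log D)^{-0.39})$ spaced $d\in\cL$. This is
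$o(\#\cL)$ by Lemma~\ref{lem:lower}.
\end{proof}

We now group the typical $d\in\cL$ in two ways. Write $d=mp_1\cdots p_k$, where
the $p_i$ are either
\begin{itemize}
\item all the prime factors of $d$ of type $2$ above $D_0$, or
\item the $k$ smallest prime factors of $d$ of type $3$ above $D_0$, for a
fixed $k$.
\end{itemize}
Let $\Sigma$ consist of $\infty$ and the primes dividing $6\Delta m$. Let $P_i$
be the set of $p\in\cR$ with the same type and short interval as $p_i$, such
that $p/p_i$ is a square in $\Q_v$ for all $v\in\Sigma$. We call the set
\[
\{mq_1\cdots q_k : q_i\in P_i\}
\]
a \emph{$2$-box} in the first case and a \emph{$3$-box} in the second. Its
members are typical, and by Lemma~\ref{lem:local} they give locally soluble
curves. Two boxes of the same kind are equal or disjoint.

Given $n$, call a box \emph{good} if it lies in $[-D,D]$ and the proportion of
its members that are $n$-exceptional is at most $1/\log D$. The boxes that
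leave $[-D,D]$ contain $O(D\ell/(\log D)^3)$ elements of $\cL$. So by
\eqref{eq:exc} and Lemmas \ref{lem:lower} and~\ref{lem:typical}, \emph{the good
boxes of either kind partition all but $o(\#\cL)$ elements of $\cL$}.

\begin{lemma}\label{lem:box}
Consider a good box, and multiples $d,d'$ of $m$ in $[-D,D]$ that are not
$n$-exceptional. Let $F\supseteq L$ be Galois of degree at most $n/2$ and
unramified at all primes not dividing $6\Delta dd'$. Let $\phi$ be a class
function on $\Gal(F/\Q)$ with $|\phi|\le1$, supported above the conjugacy class
of $S_4$ belonging to $P_i$. If $\phi$ is orthogonal to all linear characters,
then
\[
\avg_{p\in P_i}\phi(\Frob_p)=O(1/\log D).
\]
\end{lemma}

\begin{proof}
The conditions at $\Sigma$ say that $\chi(p)=\chi(p_i)$ for all characters
$\chi$ of order at most $2$ unramified outside $\Sigma$. There are
$(\log D)^{O(1)}$ of these, and we detect the conditions by averaging
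$\chi(p)\chi(p_i)$ over them. Let $x$ be the left end of the short interval.
Each $\phi\chi$ has mean zero, so Lemma~\ref{lem:cheb} gives
$\sum_{p\in P_i}\phi(\Frob_p)\ll x(\log D)^{-B}$ for every $B$.

In the same computation of $\#P_i$, only the trivial character and the sign
character of $S_4$ give main terms. These terms are equal because
$p_i\in P_i$. Hence $\#P_i\ge x(\log D)^{-O(1)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}}\label{ss:proof}

We shall evaluate the probability $\xi_r$ that $\Sel_2(E_d)$ has dimension
$r$, given that its dimension has the parity of $r$. We then evaluate the
probability $\sigma_r$ that $\alpha\in V_\infty$, given that the dimension is
$r$.

\subsubsection{Evaluation of $\xi_r$}

Consider the Markov chain on $\Z_{\ge0}$ that moves from $s$ to $s+1$ with
probability $2^{-s}$, and otherwise to $s-1$. It has period two. Its stationary
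probability distribution $\mu$ is determined by
\begin{equation}\label{eq:mu}
\mu(s+1)=\frac{2\mu(s)}{2^{s+1}-1},
\end{equation}
and gives mass $1/2$ to each parity. Put $\xi_r=2\mu(r-1)$.

\begin{proposition}\label{prop:xi}
For each $r\ge1$, the number of $d\in\cL$ with $\dim\Sel_2(E_d)=r$ is
$\xi_r\#\cL^{\pm}+o(\#\cL)$, where the sign is that of $(-1)^r$.
\end{proposition}

\begin{proof}
Take $n=192$, and choose $d=mq_1\cdots q_k$ uniformly from a good $2$-box. Let
$S_i\subseteq H^1(\Q,A)$ consist of the classes that lie in the Kummer image of
$E_d$ at $\Sigma\cup\{q_1,\dots,q_i\}$ and are unramified elsewhere. Then
$S_k=\Sel_2(E_d)$. Each $S_i$ contains $\alpha$, since $\alpha$ is trivial at
the primes of $\cR$. Put $s_i=\dim S_i-1$.

The local Tate pairings have quadratic refinements that vanish on the Kummer
images and sum to zero on global classes \cite[\S4]{PR}. They do not depend on
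the twist \cite[Lemma~5.2]{KMR1}. By Lemma~\ref{lem:local}, the plane
$H^1(\Q_{q_i},A)$ has exactly two isotropic lines: the unramified line and the
Kummer image. In particular $S_i$ depends only on $q_1,\dots,q_i$.

Remove the condition at $q_i$ from the definition of $S_i$. By Poitou--Tate
duality, the image of the resulting group in $H^1(\Q_{q_i},A)$ is an isotropic
line. It follows that $s_i=s_{i-1}+1$ if $S_{i-1}$ restricts to zero at $q_i$,
and that $s_i=s_{i-1}-1$ otherwise.

Fix $q_1,\dots,q_{i-1}$ such that $mq_1\cdots q_{i-1}$ is not $n$-exceptional,
and let $a\in S_{i-1}\setminus\{0,\alpha\}$. Let $F$ be the field cut out by
$A$, $\alpha$ and $a$. By Lemma~\ref{lem:indep}, $a$ identifies $\Gal(F/L)$
with $A$, so this group lies in the commutator subgroup of $\Gal(F/\Q)$. For
$g$ above a transposition, put $\phi(g)=1$ if $a(g)\in(g-1)A$ and $\phi(g)=-1$
otherwise. Put $\phi=0$ elsewhere. Then $\phi$ sums to zero on each coset of
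$\Gal(F/L)$. By Lemma~\ref{lem:box}, $a$ is trivial at $q_i$ with probability
$\frac12+O(1/\log D)$.

Write $s=s_{i-1}$. The kernel of restriction at $q_i$ on
$S_{i-1}/\langle\alpha\rangle$ has order $2^s$ or $2^{s-1}$, and we have shown
that its mean order is $(2^s+1)/2+O(2^s/\log D)$. So $s_i=s+1$ with probability
$2^{-s}+O(1/\log D)$. Since the box is good and $k\le10\ell$, the law of
$(s_i)$ is within $o(1)$ of that of the Markov chain started at $s_0$.

By Lemma~\ref{lem:local}, the local conditions for $S_0$ and $\Sel_2(E_1)$
differ only at $\Sigma_0$ and at primes dividing $m$ that are not of type $3$.
So $s_0\le2n_0+2n_1+O_M(1)$. As $k=n_2$, \eqref{eq:typical} gives
$k-s_0\to\infty$. The mean time for the chain to pass from $s$ to $s-1$ is
\[
\frac{\sum_{u\ge s}\mu(u)}{(1-2^{-s})\mu(s)}=1+O(2^{-s}).
\]
The time to reach $0$ is thus at least $s_0$ and has mean $s_0+O(1)$. By the
convergence theorem for the chain started at $0$, the law of $s_k$ is within
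$o(1)$ of $2\mu$ restricted to the parity of $s_0+k$. Summing over the good
$2$-boxes gives the result.
\end{proof}

\subsubsection{Some lemmas}

Fix a $3$-box and a member $d_0$ of it. Put $P=\bigcup P_i$, and let $\Gamma$ be
the Galois group of the maximal extension of $\Q$ unramified outside
$\Sigma\cup P$. For $v\in\Sigma\cup P$, fix a map from $G_v=G_{\Q_v}$ to
$\Gamma$ by choosing a place above $v$. Let $W=E_{d_0}[2^\infty]$. For $d$ in
the box, $E_d[2^\infty]$ is $W$ twisted by the character of
$\Q(\sqrt{dd_0})$, which is trivial on $G_v$ for $v\in\Sigma$. All cochains
below are continuous, and $\partial$ denotes the coboundary.

For $v\in\Sigma$, let $Z_v\subseteq C^1(G_v,W)$ be the group of cocycles whose
class comes from $E_{d_0}(\Q_v)\otimes\Q_2/\Z_2$. It is divisible, and $Z_v[2]$
consists of the $A$-valued cocycles with class in the Kummer image. Choose a
square $g^*\in\Gamma$ that has order $3$ on $A$, and put
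\[
\cC=\{c\in C^1(\Gamma,W):c(g^*)=0\},\qquad
\cD=C^2(\Gamma,W)\oplus\bigoplus_{v\in\Sigma}C^1(G_v,W)/Z_v .
\]
These are divisible torsion groups. Define $\delta_d:\cC\to\cD$ by
$\delta_dc=(\partial c,(c|_{G_v})_v)$, where $\partial$ uses the action on
$E_d[2^\infty]$. Since $g^*-1$ is bijective on $W$, each cohomology class has
exactly one cocycle in $\cC$. The local cohomology at $P$ vanishes, so
\[
\ker\delta_d=\Sel_{2^\infty}(E_d).
\]
The restriction $\delta$ of $\delta_d$ to $\cC[2]$ does not depend on $d$. Nor
does $S=\ker\delta=\Sel_2(E_d)$. Fix a basis $a_1,\dots,a_r$ of $S$.

A \emph{$j$-cube} is a set of $2^j$ members of the box, obtained by allowing
two values $q_i\ne q_i'$ for the $i$th prime when $i\le j$, and one value when
$i>j$. Let $\psi_i:\Gamma\to\F_2$ be the character of $\Q(\sqrt{q_iq_i'})$. Put
\[
\widetilde R=\Z_2[t_1,\dots,t_j]/\bigl((1+t_i)^2-1\bigr)_{i\le j},\qquad
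R=\widetilde R/2\widetilde R .
\]
Both rings have a basis of monomials $t^T=\prod_{i\in T}t_i$, and $t_i^2=0$ in
$R$. Let $\mathfrak m$ be the maximal ideal of $R$, let $t^*=t_1\cdots t_j$,
and let $\tau:R\to\F_2$ take the coefficient of $t^*$.

Let $d$ be the vertex with the primes $q_i$. Twisting the action on
$E_d[2^\infty]\otimes\widetilde R$ by $\prod(1+t_i)^{\psi_i}$ gives a map
$\tilde\delta:\cC\otimes\widetilde R\to\cD\otimes\widetilde R$. The
substitutions $t_i\mapsto0,-2$ specialize it to the maps at the $2^j$
vertices. On $2$-torsion it is a map
$\delta_R:\cC[2]\otimes R\to\cD[2]\otimes R$ that depends only on the $\psi_i$.
Its coefficient module $A_R=A\otimes R$ carries the perfect
$\Gamma$-invariant pairing
\[
\langle a\otimes u,\,b\otimes u'\rangle=e(a,b)\tau(uu').
\]
Put $S_R=\ker\delta_R$.

Call $\zeta=(h,(u_v)_v)\in\cD[2]\otimes R$ \emph{closed} if $\partial h=0$ and
$\partial u_v=h|_{G_v}$ for all $v\in\Sigma$. For $q\in P$ all $H^i(\Q_q,A_R)$
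vanish, so we can also choose $u_q$ with $\partial u_q=h|_{G_q}$. Given
$b\in S_R$, there is $\varepsilon\in C^2(\Gamma,\F_2)$ with
$\partial\varepsilon=h\cup b$, because $H^3(\Gamma,\F_2)=H^3(\R,\F_2)$. Define
\begin{equation}\label{eq:pair}
[\zeta,b]=\sum_{v\in\Sigma\cup P}\inv_v(u_v\cup b+\varepsilon)\in\F_2 .
\end{equation}

\begin{lemma}\label{lem:dual}
This is a perfect pairing between
$\{\text{closed elements}\}/\operatorname{im}\delta_R$ and $S_R$. When $j=0$, if
$w\in\cC$ and $2w\in\ker\delta_d$, then $\delta_dw$ is closed and
$[\delta_dw,b]=\mathrm{CT}(2w,b)$.
\end{lemma}

\begin{proof}
The local conditions at $\Sigma$ are their own annihilators. Together with
reciprocity, this shows that \eqref{eq:pair} is independent of choices. It
vanishes on $\delta_Rc$, as one sees by taking $\varepsilon=c\cup b$.

Let $T^i\subseteq H^i(\Gamma,A_R)$ be the subgroup of classes that are trivial
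at all of $\Sigma\cup P$. The map $\zeta\mapsto h$ sends the closed elements
modulo $\operatorname{im}\delta_R$ onto $T^2$. Its kernel is the quotient of
$\bigoplus_{v\in\Sigma}H^1(\Q_v,A_R)$ by the local conditions and the global
classes. By Poitou--Tate duality \cite[I.4.10]{Mi}, \eqref{eq:pair} pairs this
kernel perfectly with $S_R/T^1$, and it pairs $T^2$ perfectly with $T^1$. This
proves the first claim. The second is the cochain definition of the
Cassels--Tate pairing \cite[I.6.9]{Mi}, \cite{MS}.
\end{proof}

Write $\cC=\cC_0\oplus\cC_1$, where $\cC_0=(\Q_2/\Z_2)^r$ and $a_i$ is the
element of order $2$ in the $i$th factor. Divisible groups are injective, so
there are homomorphisms
\[
\pi:\cD\to\cC_1,\qquad \Lambda=(\Lambda_1,\dots,\Lambda_r):\cD\to(\Q_2/\Z_2)^r
\]
such that $\pi\delta$ is the identity on $\cC_1[2]$, and
$\Lambda_i\zeta=[\zeta,a_i]$ for closed $\zeta\in\cD[2]$. Here $\F_2$ is
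identified with $\frac12\Z/\Z$. We fix these choices for the whole box. By
Lemma~\ref{lem:dual},
\begin{equation}\label{eq:zero}
\text{a closed $\zeta\in\cD[2]$ with $\pi\zeta=0$ and $\Lambda\zeta=0$ is zero.}
\end{equation}

The endomorphism $\pi\delta_d-1$ of $\cC_1$ kills $\cC_1[2]$, so it is locally
nilpotent and $\pi\delta_d$ is bijective on $\cC_1$. Hence for $u\in\cC_0$ there
is a unique $w_d(u)\in u+\cC_1$ with $\pi\delta_dw_d(u)=0$. Define
$N_d\in\Mat_r(\Z_2)$ by
\[
N_du=\Lambda\delta_dw_d(u).
\]
For $u\in S$ we have $w_d(u)=u$, so $N_d\equiv0\pmod2$.

\begin{lemma}\label{lem:matrix}
The spaces $V_1,\dots,V_j$ are determined by $N_d$ modulo $2^j$, and the form
$(\ ,\ )_j$ is determined by $N_d$ modulo $2^{j+1}$. Changing the latter by
$2^jC$ changes $(a,b)_j$ by $b^{\mathsf T}Ca$.
\end{lemma}

\begin{proof}
Every element of $\ker\delta_d$ has the form $w_d(u)$ with $N_du=0$.
Conversely, suppose that $N_du=0$. By induction on the order of $u$ we may
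assume that $2w_d(u)\in\ker\delta_d$. Then $\delta_dw_d(u)$ is closed, so it is
zero by \eqref{eq:zero}. Thus $w_d$ identifies $\ker N_d$ with
$\Sel_{2^\infty}(E_d)$, which gives the claim on $V_1,\dots,V_j$. For
$a,b\in V_j$, choose $u\in\cC_0$ with $2^ju=a$ and $N_d(2u)=0$. By
Lemma~\ref{lem:dual}, $(a,b)_j=b^{\mathsf T}N_du$, and the other claims follow.
\end{proof}

The same construction applies to the map $\tilde\delta$ of a $j$-cube. Indeed
$\pi\tilde\delta-1$ is again locally nilpotent, because each $t_i$ is nilpotent
modulo any power of $2$. We obtain a lift $\tilde w$ and a matrix
$\Theta=\sum_T\Theta_Tt^T\in\Mat_r(\widetilde R)$, which specializes to the
matrices $N_d$ at the vertices. Let $d(T)$ be the vertex that uses $q_i'$
exactly for $i\in T$. By M\"obius inversion,
\begin{equation}\label{eq:diff}
(-2)^{|T|}\Theta_T=\sum_{T'\subseteq T}(-1)^{|T\setminus T'|}N_{d(T')} .
\end{equation}
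The reduction of $\Theta$ modulo $2$ has $(i,l)$ entry
$\Lambda_i\delta_R\tilde w(a_l)$. It depends only on the characters, and we
denote it by $\overline\Theta(\psi_1,\dots,\psi_j)$.

The next lemma is the heart of the proof. We write
$\lambda\cdot N=\sum\lambda_{il}N_{il}$.

\begin{lemma}\label{lem:top}
Let $1\le j\le k$, and fix $q_i\ne q_i'$ in $P_i$ for $i<j$. Suppose that
$\overline\Theta(\psi_1,\dots,\psi_{j-1})=0$, and that
$\lambda\in\Mat_r(\F_2)$ is not symmetric. Then there are a Galois field
$F\supseteq L$ and a class function $\phi$ on $\Gal(F/\Q)$ such that:
\begin{enumerate}
\item $F$ has degree $O_{r,j}(1)$ and is unramified outside
$\Sigma\cup\{q_i,q_i':i<j\}$;
\item $\phi$ is $\pm1$ on the elements that have order $3$ on $A$, is zero
elsewhere, and is orthogonal to all linear characters;
\item if $q\ne q'$ lie in $P_j$, and $\psi$ is the character of
$\Q(\sqrt{qq'})$, then the coefficient $\theta$ of $t_1\cdots t_j$ in
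$\overline\Theta(\psi_1,\dots,\psi_{j-1},\psi)$ satisfies
\[
(-1)^{\lambda\cdot\theta}=\phi(\Frob_q)\phi(\Frob_{q'}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$, $\mathfrak m$, $t^*$, $\tau$ and $\tilde w$ refer to the first $j-1$
characters.

\emph{Step 1: lifting the basis.} Put
$\tilde a_l=\tilde w(a_l)\in\cC[2]\otimes R$, so that
$\tilde a_l\equiv a_l\pmod{\mathfrak m}$. The closed element
$\delta_R\tilde a_l=\sum\zeta_Tt^T$ is killed by $\pi$, and by hypothesis also
by $\Lambda$. If $T$ were minimal with $\zeta_T\ne0$, then $\zeta_T$ would be
closed in $\cD[2]$, contrary to \eqref{eq:zero}. So $\tilde a_l\in S_R$.

Since $\pi\delta_R$ is bijective on $\cC_1[2]\otimes R$, the $\tilde a_l$ form
an $R$-basis of $S_R$. It also follows that each closed element is congruent
modulo $\operatorname{im}\delta_R$ to exactly one that is killed by $\pi$.
By Lemma~\ref{lem:dual} there are therefore $b_l\in S_R$ with
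\begin{equation}\label{eq:b}
\sum_i\lambda_{il}\,\tau(\Lambda_i\zeta)=[\zeta,b_l]
\qquad\text{for all closed $\zeta$ with $\pi\zeta=0$.}
\end{equation}
Taking $\zeta\in t^*\cD[2]$ shows that
$b_l\equiv\sum_i\lambda_{il}\tilde a_i\pmod{\mathfrak mS_R}$.

Regard $\tilde a=(\tilde a_l)$ and $b=(b_l)$ as cocycles with values in
$A_R^r$, and give this module the sum of the pairings. The class of
$\tilde a\cup b$ is trivial at every place of $\Sigma\cup P$. Since $\Q$ has
class number one, $H^2(\Gamma,\F_2)$ injects into the product of these local
groups. So $\tilde a\cup b=\partial\gamma$ for some
$\gamma\in C^1(\Gamma,\F_2)$. For $p\in P$, write
$\tilde a|_{G_p}=\partial y_p$ with $y_p\in A_R^r$. Then
\[
\gamma_p=\gamma|_{G_p}+y_p\cup b
\]
is a homomorphism $G_p\to\F_2$. After adding to $\gamma$ the characters of
suitable fields $\Q(\sqrt p)$ with $p\in P$, we may assume that every
$\gamma_p$ is unramified.

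\emph{Step 2: the coefficient $\theta$.} Adjoining the character $\psi$
replaces the coboundary $\partial c$ by $\partial c+t_j\,\psi\cup c$. The lift
of $a_l$ becomes $\tilde a_l+t_jc_l$ for some $c_l\in\cC[2]\otimes R$. Its image
is $t_j\zeta_l$, where
\[
\zeta_l=\delta_Rc_l+(\psi\cup\tilde a_l,\,0).
\]
This element is closed, since $\psi$ is trivial at $\Sigma$, and it is killed
by $\pi$. We have $\theta_{il}=\tau(\Lambda_i\zeta_l)$, so \eqref{eq:b} gives
$\lambda\cdot\theta=\sum_l[(\psi\cup\tilde a_l,0),b_l]$. To evaluate this sum
by \eqref{eq:pair}, we may take $\varepsilon=\psi\cup\gamma$ and
$u_p=\psi\cup y_p$ for $p\in P$. The places of $\Sigma$ contribute nothing.
Since $\psi$ is ramified only at $q$ and $q'$, we get
\begin{equation}\label{eq:frob}
\lambda\cdot\theta=\sum_{p\in P}\inv_p(\psi\cup\gamma_p)
=\gamma_q(\Frob_q)+\gamma_{q'}(\Frob_{q'}).
\end{equation}

\emph{Step 3: the field.} Because $\partial\gamma=\tilde a\cup b$, the formula
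\[
g(z,x,c)=\bigl(z+\langle\tilde a(g),gx\rangle+c\gamma(g),\ gx+c\,b(g),\ c\bigr)
\]
defines an action of $\Gamma$ on $\F_2\oplus A_R^r\oplus\F_2$. Let $F$ be the
field that it cuts out. Then $F\supseteq L$, since $\alpha\in S$. If $p\in P$ is
not one of the $q_i,q_i'$, then inertia at $p$ acts trivially on $A_R$, and
$\tilde a$, $b$ and $\gamma_p$ vanish on it. This proves (1).

If $g$ has order $3$ on $A$, put $\phi(g)=1$ when $g$ fixes a vector with
$c=1$, and $\phi(g)=-1$ otherwise. Put $\phi=0$ elsewhere. This is a class
function. For such $g$, the map $g-1$ is bijective on $A_R^r$, so we can write
$b(g)=(g-1)x$ and $\tilde a(g)=(g-1)y$. A fixed vector with $c=1$ exists exactly
when
\[
\gamma(g)+\langle\tilde a(g),gx\rangle=\gamma(g)+\langle y,b(g)\rangle
\]
is zero. Hence $\phi(\Frob_q)=(-1)^{\gamma_q(\Frob_q)}$ for $q\in P_j$, and
\eqref{eq:frob} gives (3).

\emph{Step 4: orthogonality.} Let $\Gamma'$ be the kernel of the action on
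$A_R$. The image of the homomorphism $\tilde a:\Gamma'\to A_R^r$ is stable under
$\Gamma$. It is an $R$-submodule, because a generator of tame inertia at $q_i$
acts as $1+t_i$. By Lemma~\ref{lem:indep} it surjects onto $A^r$, so by
Nakayama's lemma it is all of $A_R^r$.

Given $x,y\in A^r$, choose $g,h\in\Gamma'$ with $\tilde a(g)=t^*x$ and
$\tilde a(h)=y$. Their commutator changes only the first coordinate, by
$z\mapsto z+\kappa c$, where
\[
\kappa=\langle\tilde a(g),b(h)\rangle+\langle\tilde a(h),b(g)\rangle
=\sum_{i,l}(\lambda_{il}+\lambda_{li})\,e(x_l,y_i).
\]
As $\lambda$ is not symmetric, we can arrange that $\kappa=1$. Multiplication
by this commutator changes the sign of $\phi$ and preserves every linear
character. This proves (2).
\end{proof}

\subsubsection{Evaluation of $\sigma_r$}

\begin{proposition}\label{prop:sigma}
Fix $r$ and $k$, and let $n$ be large in terms of them. Choose $d$ uniformly
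from a good $3$-box with $\dim S=r$. Then, uniformly in the box, the law of
$(V_1,\dots,V_{k+1})$ is within $o(1)$ of the following one: $V_1=S$, and each
$V_{j+1}$ is the kernel of a uniformly random alternating form on $V_j$.
\end{proposition}

\begin{proof}
Let $1\le j\le k$. By Lemma~\ref{lem:matrix}, it suffices to show that the law
of $N_d$ modulo $2^{j+1}$ changes by $o(1)$ on translation by $2^jC$, for each
alternating matrix $C$ over $\F_2$. By Fourier inversion, it suffices to show
that
\[
\Phi(d)=\exp\bigl(2\pi i\,\lambda\cdot N_d/2^{j+1}\bigr)
\]
has average $o(1)$ whenever $\lambda\in\Mat_r(\Z)$ is not symmetric modulo $2$.

Fix the primes with index greater than $j$. Write $\Phi=\Phi(\mathbf q,q)$ and
$N_d=N(\mathbf q,q)$, with $\mathbf q\in P_1\times\dots\times P_{j-1}$ and
$q\in P_j$. Fix $q_0\in P_j$, and partition the tuples $\mathbf q$ according to
the value of $N(\mathbf q,q_0)$ modulo $2^j$. There are at most $2^{jr^2}$
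parts, so it is enough to treat one part $Y$.

For a $(j-1)$-cube $Q$ of tuples $\mathbf q$, let $\nabla_Q(q)$ be the
alternating sum of $N(\mathbf q,q)$ over its vertices. Applying the
Cauchy--Schwarz inequality once in each of the first $j-1$ variables gives
\begin{equation}\label{eq:CS}
\Bigl|\avg_{\mathbf q,q}1_Y(\mathbf q)\Phi(\mathbf q,q)\Bigr|^{2^{j-1}}
\le\avg_Q1_{Q\subseteq Y}
\Bigl|\avg_q\exp\bigl(2\pi i\,\lambda\cdot\nabla_Q(q)/2^{j+1}\bigr)\Bigr|+o(1).
\end{equation}
The error accounts for the terms with $q_i=q_i'$ for some $i$. Since the box is
good, we may also discard those $Q$ for which $mq_1\cdots q_{j-1}$ or
$mq_1'\cdots q_{j-1}'$ is $n$-exceptional.

Let $Q\subseteq Y$, and apply \eqref{eq:diff} to the cube $Q\times\{q_0\}$. For
$T\ne\emptyset$ the right side is divisible by $2^j$, while $|T|<j$, so
$\Theta_T$ is even. The matrix $\Theta_\emptyset$ is always even. Hence
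$\overline\Theta(\psi_1,\dots,\psi_{j-1})=0$, and Lemma~\ref{lem:top} applies.

Next apply \eqref{eq:diff} to $Q\times\{q_0,q\}$, where $q\ne q_0$. It gives
\[
\nabla_Q(q)-\nabla_Q(q_0)\equiv2^j\theta\pmod{2^{j+1}},
\]
with $\theta$ as in Lemma~\ref{lem:top}(3). So the exponential in
\eqref{eq:CS} equals $\phi(\Frob_q)$ times a constant of modulus one. Its
average over $q$ is $O(1/\log D)$ by Lemma~\ref{lem:box}.
\end{proof}

In the limiting law, each step from a space of dimension at least $2$ lowers
the dimension with probability at least $1/2$. So the probability that
$\dim V_{k+1}\le1$ tends to $1$ as $k\to\infty$. In that case
$V_\infty=V_{k+1}$, and its dimension has the parity of $r$. The law is
invariant under $\mathrm{GL}(S)$, so all $2^r-1$ lines of $S$ are equally
likely. Put
\[
\sigma_r=\begin{cases}1/(2^r-1)&\text{if $r$ is odd,}\\
0&\text{if $r$ is even.}\end{cases}
\]
Let $\cL_r$ be the set of $d\in\cL$ with $\dim\Sel_2(E_d)=r$. Sum over the good
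$3$-boxes, and let first $D$ and then $k$ tend to infinity. We find that
$o(\#\cL)$ elements of $\cL_r$ have corank at least $2$, and that
\begin{equation}\label{eq:sigma}
\#\{d\in\cL_r:\alpha\in V_\infty\}=\sigma_r\#\cL_r+o(\#\cL).
\end{equation}

\subsubsection{Conclusion of the proof of Theorem~\ref{thm:uniform}}

The $\xi_r$ of each parity sum to $1$. So by Proposition~\ref{prop:xi}, the sets
$\cL_r$ with $r>r_0$ make up an arbitrarily small proportion of $\cL$ when
$r_0$ is large, and we may sum the preceding estimates over $r$. This proves
the statement on coranks. By \eqref{eq:manin} and \eqref{eq:sigma}, the number
of unobstructed twists is $\rho\,\#\cL^-+o(\#\cL)$, where by \eqref{eq:mu}
\[
\rho=\sum_{r\text{ odd}}\xi_r\sigma_r
=\sum_{r\text{ odd}}\frac{2\mu(r-1)}{2^r-1}
=\sum_{r\text{ odd}}\mu(r)=\frac12 .
\]
This proves Theorem~\ref{thm:uniform}.

\subsection{The density of twists with root number $-1$}\label{ss:root}

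The next proposition completes the proof of Theorem~\ref{thm:fixed}.

\begin{proposition}\label{prop:root}
Suppose that, along an admissible sequence, either $f$ has a real root or
$\Delta$ has a prime factor $p_0>(\log D)^2$. Then
$\#\cL^-=(\frac12+o(1))\#\cL$.
\end{proposition}

\begin{proof}
By Hilbert reciprocity, the root number of $E_d$ is
$\prod_vw_v(E_d)(d,-1)_v$, where $w_v$ is the local root number. The factor at
$v$ depends only on the class of $d$ in $\Q_v^\times/\Q_v^{\times2}$. It is $1$
at primes not dividing $6\Delta$, and it is $-\operatorname{sgn}d$ at $\infty$.
At a prime $p\notin\Sigma_0$ dividing $\Delta$ but not $d$, the reduction is
multiplicative and the factor is $w_p(E_1)\bigl(\frac dp\bigr)$.

Fix a nonzero integer $m$ with no prime factor above $D_0$, and fix $k$
distinct short intervals, where $\ell/100\le k\le10\ell$. Consider the set of
products $mu$, where $u$ is a product of one prime of $\cR$ from each interval.
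As before, the sets of this kind that lie in $[-D,D]$ cover all but $o(\#\cL)$
elements of $\cL$.

Let $U=\prod_{p\mid6\Delta}\Z_p^\times/\Z_p^{\times2}$, a group of order
$(\log D)^{O(1)}$. By Lemma~\ref{lem:cheb}, a nontrivial character of $U$ has
average $O((\log D)^{-B})$ over the primes of $\cR$ in a short interval, with
one exception. The exception is the sign character of $S_4$, whose average is
$\frac15+o(1)$. Since $k\to\infty$, the law of the class $\bar u\in U$ is within
$o(1)$ of uniform. By Lemma~\ref{lem:local} and the formula above, the pair
$(m,\bar u)$ determines both the root number of $E_{mu}$ and whether $C_{mu}$ is
locally soluble.

If $f$ has a real root, the involution $(m,\bar u)\mapsto(-m,-\bar u)$ preserves
local solubility and reverses the root number. In the other case
$p_0\notin\Sigma_0$ by (A2), and the multiples of $p_0$ in $[-D,D]$ number
$o(\#\cL)$. For $p_0\nmid m$, changing the component of $\bar u$ at $p_0$ has the
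same two properties.
\end{proof}

\section{The density of unobstructed equations ordered by height}
\label{sec:all}

Fix $\eta>0$, let $\exp((\log X)^\eta)\le D\le X$, and let $X\to\infty$. In this
section $f$ runs over the forms with $H(f)\le X$ and $\Delta\ne0$, and we write
$\cL_f$ for $\cL$.

\begin{lemma}\label{lem:adm}
For each $\epsilon>0$, one can discard at most $\epsilon X^5$ forms for each
large $X$ so that every sequence of remaining pairs $(f,D)$ is admissible, with
$M$ depending only on $\epsilon$ and $\eta$, and satisfies the hypothesis of
Proposition~\ref{prop:root}.
\end{lemma}

\begin{proof}
By Hilbert irreducibility, all but $o(X^5)$ forms are generic. We discard those
with $|\Delta|<\kappa X^6$, for a small $\kappa>0$.

The polynomial $\Delta$ has degree $6$ and is nonzero modulo each prime $p$. So
$p\mid\Delta$ for $O(X^5/p+X^4)$ forms. Hence $\Delta$ has $O(\log\log X)=O(\ell)$
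distinct prime factors on average, which gives (A1) outside a small proportion
of forms.

Next let $b\ll X^6$ be squarefree. Either $b$ has a prime factor above
$X^{1/2}$, or it has a divisor between $\min(b,X^{1/2})$ and $X$. In both cases
$b\mid\Delta$ for $O(X^5b^{-1/13})$ forms. By \eqref{eq:bad}, for each $n$ the
integer $\Delta$ is $n$-exceptional for only $o(X^5)$ forms. Letting $n$ grow
slowly with $X$ gives (A3).

We turn to (A2). The forms $f/X$ lie in a compact subset of the real quartics
with $\Delta\ne0$, on which $\mathrm{SL}_2(\R)$ acts properly. So each
$\mathrm{GL}_2(\Z)$-class contains $O_\kappa(1)$ of our forms. By
\cite[Theorem~2.13]{BS}, the number of irreducible classes with
$\max(|I|^3,J^2)\ll X^6$ and with $p^2\mid\Delta$ for some prime $p>Y$ is
$O(X^5/\log Y)+o(X^5)$. For each $p\le Y$, the density of forms with
$p^i\mid\Delta$ tends to $0$ as $i\to\infty$. So we may assume that the squares
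dividing $\Delta$ are bounded.

Each elliptic curve $E$ now arises as $E_1$ from $O(1)$ pairs $(I,J)$. By
Lemma~\ref{lem:local}, $\alpha$ lies in the Kummer image of $E_1$ outside the
bounded set $\Sigma_0$, which leaves $O(\#\Sel_2(E))$ possibilities for
$\alpha$. The invariants and $\alpha$ determine $f$ up to the action
$f\mapsto(\det g)^{-2}f\circ g$ of $\mathrm{PGL}_2(\Q)$.

Suppose that a primitive integer matrix $g$ of determinant $\pm b$ takes $f$ to
an integral form. Putting $g$ in Smith normal form, we see that $f$ is
$\mathrm{GL}_2(\Z)$-equivalent to a form whose last two coefficients are
divisible by $b$ and $b^2$. Then $b^2\mid\Delta$, so $b$ is bounded. Thus each
$E$ arises from $O(\#\Sel_2(E))$ of our forms. By \cite[Theorem~1.1]{BSS}, the
sum of $(\#\Sel_2(E))^2$ over the elliptic curves of height $O(X^6)$ is
$O(X^5)$. So $\dim\Sel_2(E_1)>M$ for only $O(2^{-M}X^5)$ of our forms, and (A2)
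follows on taking $M$ large.

Finally, (A1), (A2) and $|\Delta|\ge\kappa X^6$ force $\Delta$ to have a prime
factor greater than $(\log D)^2$.
\end{proof}

\begin{lemma}\label{lem:moments}
We have
\[
\sum_f\#\cL_f\gg\frac{X^5D}{(\log D)^{3/8}}
\qquad\text{and}\qquad
\sum_f(\#\cL_f)^2\ll\frac{X^5D^2}{(\log D)^{3/4}} .
\]
\end{lemma}

\begin{proof}
A quartic over $\F_p$ has no root with probability $\frac38+O(1/p)$, by
\cite[Lemma~8]{BCF}. So, as $f$ varies, the events $p\in\cR$ for
$p\le D^{1/10}$ have probability $\frac58+O(1/p)$. They are pairwise
independent up to an error $O(X^{-1/2})$. Hence the sum of $1/p$ over
$p\in\cR$ with $p\le D^{1/10}$ has mean $\frac58\ell+O(1)$ and variance $O(1)$.
It is therefore at least $\frac58\ell-O(1)$ for half of the forms. The first
bound now follows from Lemma~\ref{lem:lower} and Lemma~\ref{lem:adm} with
$\epsilon=1$.

The second sum counts triples $(f,d,d')$ with $C_d$ and $C_{d'}$ locally
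soluble. For each $p\ge5$, such a triple avoids the classes modulo $p^2$ in which
$f$ has no root modulo $p$ and $p$ exactly divides $d$ or $d'$. These classes
have density $3/(4p)+O(1/p^2)$. Selberg's upper bound sieve, with primes up to a
small power of $D$, gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Apply Lemma~\ref{lem:adm}. By Theorem~\ref{thm:uniform} and
Proposition~\ref{prop:root}, each remaining $f$ has $(\frac14+o(1))\#\cL_f$
unobstructed twists, and $o(\#\cL_f)$ locally soluble twists of corank at least
$2$. These estimates are uniform in $f$, since they hold along every sequence.
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:moments}, the discarded
forms account for a proportion $O(\epsilon^{1/2})$ of the locally soluble
equations. Now let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:points}]
A curve with a rational point is unobstructed, which gives the first claim. For
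almost all unobstructed $C_d$ the corank is one, so that
$V_\infty=\langle\alpha\rangle$. Given (C), the curve $E_d$ then has rank one,
and $V_\infty$ is the image of $E_d(\Q)/2E_d(\Q)$. So $\alpha$ lies in this
image, which means that $C_d(\Q)\ne\emptyset$.
\end{proof}

\end{document}
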